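\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbf{F}}
\newcommand{\WH}{\textup{WHolant}}
\newcommand{\PWH}{\textup{Pl-WHolant}}
\newcommand{\PH}{\textup{Pl-Holant}}

\begin{document}
\title{Domain collapse and a dichotomy for\\ weighted planar Holant problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The FKT algorithm counts the perfect matchings of a planar graph under arbitrary edge weights. We ask which other local counting problems, on domains of any size, can be solved with the same freedom.

We prove that for every finite domain and every finite set of complex algebraic signatures, the planar Holant problem with edge weights is either \#P-hard or solvable in polynomial time. The signatures need not be symmetric, and may be read in either direction around a vertex. In the tractable case the domain collapses: a recursion of bounded depth leaves only products of matrices and matchgate networks with one bit on each edge. For symmetric signatures we get a decidable trichotomy, in which FKT accounts for every problem that is hard in general and tractable in the plane. The proof uses the polytope spanned by the support of a signature, together with elementary matchgate transformations.
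\end{abstract}

\section{Introduction}

A holographic algorithm \cite{Val} translates a planar counting problem into a weighted sum of perfect matchings, which the FKT algorithm evaluates in polynomial time \cite{TF,Kas}. The problems it treats are Holant problems. Each edge takes one of $n$ colours, each vertex applies a function, called its signature, to the colours around it, and we sum the product of these functions over all colourings.

Perfect matchings use two colours, so one may hope that larger domains hold stronger algorithms. The base collapse theorems address one form of this hope. Under rank conditions, $\lfloor\log_2 n\rfloor$ matchgate bits on an edge are as good as any larger number. This was proved for small $n$ in \cite{CL,CFcol}, and for all $n$ by Xia \cite{Xia} and Chen \cite{Chen}. Without such conditions the collapse can fail \cite{LMfail}.

These results start from a problem that already has a holographic algorithm. The question behind them is which planar problems have any polynomial time algorithm, and whether matchgates explain them. For $n=2$, matchgates explain all the additional tractable cases of planar \#CSP \cite{CLX,GW,CFuni}, while planar Holant problems have further ones \cite{CFGW,FCST}. For arbitrary $n$, planar graph homomorphisms with nonnegative weights were classified recently \cite{LMhom,CT}. So were real symmetric signatures with all unary functions added \cite{Li}, a setting that excludes perfect matchings from the tractable side. Zhou \cite{Zhou} gives a Holant dichotomy on all domains for general graphs. The planar classification on larger domains is open, and Whistler \cite{Whi} shows that it cannot have a decidable criterion unless $\mathrm{FP}=\#\mathrm{P}$.

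We answer the question in the setting where FKT itself works: the input gives a weight to every colour on every edge. In physical terms, this is a vertex model in arbitrary local fields. As in \cite{Xia}, a signature may be applied clockwise or anticlockwise. We prove the following for every $n$.
\begin{itemize}
\item For every finite set of complex algebraic signatures, of any arities, the weighted planar problem is \#P-hard or in polynomial time. One forbidden gadget separates the two cases (Theorem \ref{main}).
\item The same dichotomy holds without edge weights, if the set contains a symmetric binary signature with multiplicatively independent eigenvalues (Corollary \ref{unweighted}).
\item For symmetric signatures the classification is decidable, and FKT is universal. Every problem that becomes tractable only in the plane does so through Boolean matchgates with bases of size $n\times2$ (Theorem \ref{symmetric}).
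\end{itemize}
No unary, equality or pinning signature is assumed to be present. We do not classify all unweighted planar problems.

Edge weights let us pass from a signature to any face of the polytope spanned by its support. We show that almost every kind of triangular face causes hardness, and the few remaining kinds determine the whole support. This extends the description of even $\Delta$-matroids by the edges of their polytopes \cite{BGW}. To control the values, we rebuild the slash and exchange transformations of \cite{LX,Xia} from the given signatures. Edges of fixed colour get in the way, because they cannot cross other edges. We remove them by reading a coloured network as a van Kampen diagram, a viewpoint used for undecidability in \cite{Whi}. No earlier dichotomy theorem is used.

Section \ref{obs} defines the forbidden gadget, and Section \ref{ele} builds the transformations. Section \ref{can} gives a canonical form for one signature. The algorithm and the main theorems are in Section \ref{col}.

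\section{Preliminary}

\subsection{Counting problem}

Let $[n]$ be a set of $n$ \emph{colours}. A \emph{signature} is a function $f:[n]^k\to\overline{\mathbb Q}$, and its arguments are its \emph{legs}. The reverse of a word $u$ is $u^r$, and $\delta_u$ is the signature that is $1$ at $u$ and $0$ elsewhere. The \emph{mirror} of $f$ is $f^r(u)=f(u^r)$.

A \emph{network} is a multigraph with a signature $f_v$ on the ordered half-edges of each vertex $v$, and a weight function $w_e$ on the colours of each edge $e$. Its value is
\[
Z=\sum_{x:E\to[n]}W(x),\qquad W(x)=\prod_e w_e(x_e)\prod_v f_v(x|_v).
\]
A colouring $x$ is \emph{valid} if $W(x)\ne0$.

Fix a finite set $\F$ of signatures. The problem $\WH(\F)$ asks for $Z$, given a network over $\F$ with rational weights. In $\PWH(\F)$ the network is embedded in the plane, and the legs of each vertex appear in cyclic order, in either direction. Equivalently, we assume from now on that $\F$ is closed under mirrors, and read all legs anticlockwise. In $\PH(\F)$ all weights are $1$. Reductions are polynomial time Turing reductions.

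\subsection{Gadget and face}

A \emph{gadget} is a network drawn in a disc, with algebraic weights and with dangling edges ending on the boundary. It may be disconnected, and an edge may dangle at both ends. Summing over the inner edges gives its signature. An \emph{interval} is a set of cyclically consecutive legs. Two constructions are always planar: joining two gadgets along one leg, and joining a gadget to its mirror along an interval.

Identify $x\in[n]^k$ with the $0$-$1$ vector in $\mathbb R^{k\times n}$ that has ones at the positions $(i,x_i)$. The points of the support of $f\neq0$ are then the vertices of a polytope. For a linear function $\omega$, keep the entries of $f$ at the support points that maximize $\omega$, and set the others to $0$. The result is a \emph{face} of $f$.

Restricting the legs to lists of colours gives a face, if the result is nonzero. In particular we can \emph{pin} a leg to one colour. A pinned leg does not disappear. It stays as a constant leg.

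A face with two support points is a \emph{move}, and its \emph{length} is the number of legs on which they differ. A face with three support points is a \emph{triangle}. Moves are the edges of the polytope. Hence they connect the support, and at any support point that does not maximize a linear function, some move increases that function.

\begin{definition}
The \emph{available} signatures form the smallest set that contains $\F$ and is closed under gadgets, faces and nonzero scalar multiples.
\end{definition}

This set is closed under mirrors. Distinct colourings of a gadget give distinct monomials in its weights. So for generic weights, its support consists exactly of the boundary values of its valid colourings.

Fixing the colours of some legs gives a \emph{slice}, which is a function of the other legs. Two slices \emph{overlap} if their supports meet. They are \emph{skew} if they overlap and are not proportional. Two colours on a leg are \emph{twins} if their slices are nonzero and proportional.

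\subsection{Interpolation}

Nonzero numbers $\lambda_1,\dots,\lambda_n$ satisfy the \emph{lattice condition} \cite{CGW} if no nonzero integer vector $m$ with $\sum m_c=0$ has $\prod\lambda_c^{m_c}=1$. Distinct primes are an example. Let $\Lambda$ be the binary signature $\mathrm{diag}(\lambda_1,\dots,\lambda_n)$ for algebraic numbers satisfying this condition.

\begin{lemma}\label{interp}
If $\mathbf G$ is a finite set of available signatures, then $\PH(\mathbf G\cup\{\Lambda\})$ reduces to $\PH(\F\cup\{\Lambda\})$.
\end{lemma}

\begin{proof}
Mark places on the edges of an instance, in a bounded number of classes, and insert $\Lambda^{s_j}$ at each place of class $j$. The value becomes
\[
\sum_m Z_m\prod_j\Big(\prod_c\lambda_c^{m_{jc}}\Big)^{s_j},
\]
where $Z_m$ sums the colourings in which $m_{jc}$ places of class $j$ have colour $c$. There are polynomially many tables $m$. By the lattice condition, a tensor product of Vandermonde systems recovers all $Z_m$.

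With one class, this simulates any fixed edge weight. To simulate a face of $f$, replace its $N$ occurrences by $f$ and put their $j$th legs in class $j$. Then add the $Z_m$ for which $\omega(m)$ is $N$ times the maximum of $\omega$ on the support. Gadgets and scalars are simulated by substitution. The lemma follows by induction on the construction of $\mathbf G$.
\end{proof}

\subsection{Matchgate and $\Delta$-matroid}

A \emph{matchgate signature} is the Boolean signature of a planar gadget for weighted perfect matchings. Write a Boolean signature as an element $f=\sum_{I}f(I)\,\xi_I$ of the exterior algebra, where $I$ is the set of legs of value $1$ and $\xi_I$ is the product of the $\xi_i$, $i\in I$, in increasing order.

A nonempty Boolean relation is an \emph{even $\Delta$-matroid} if it has the following property. For any tuples $x,y$ in it and any $i$ with $x_i\ne y_i$, there is $j\ne i$ with $x_j\ne y_j$ such that flipping $x_i$ and $x_j$ in $x$ stays in the relation. A Boolean support whose moves all have length $2$ is an even $\Delta$-matroid: pin the legs where $x$ and $y$ agree, and take a move at $x$ that changes $i$.

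We use three known results.

\begin{theorem}[\cite{Kas,Val,CG}]\label{fkt}
For any numbers $A_{ij}$, the signature $\exp(\sum_{i<j}A_{ij}\xi_i\xi_j)$, whose entries are the principal Pfaffians of $A$, is a matchgate signature. Matchgate signatures are closed under scalar multiples and under flipping, weighting or fixing a bit. Plane weighted networks over a fixed finite set of them can be evaluated in polynomial time.
\end{theorem}

\begin{theorem}[\cite{KKR}]\label{kkr}
Suppose every variable of a Boolean CSP instance occurs twice, and every constraint is an even $\Delta$-matroid given by its tuples. Then one can find a solution, or decide that none exists, in polynomial time.
\end{theorem}

\begin{theorem}[\cite{Vad}]\label{vadhan}
Counting the independent sets of a planar graph is \#P-hard.
\end{theorem}

\section{Obstruction}\label{obs}

\subsection{Hardness}

\begin{definition}
An \emph{obstruction} is an available signature whose legs split into three intervals $U,V,Y$ such that
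\[
g=\delta_{u_0}\otimes\delta_{v_0}\otimes g_0+\delta_{u_1}\otimes\delta_{v_1}\otimes g_1,
\]
where $u_0\ne u_1$, $v_0\ne v_1$, and the functions $g_0,g_1$ on $Y$ are skew.
\end{definition}

Intuitively, one bit passes from $U$ to $V$, and $Y$ sees it imperfectly.

\begin{lemma}\label{gram}
Let $g_0,g_1$ be skew functions on legs $Y$. There are weights on these legs for which
$K(a,b)=\sum_y w(y)g_a(y)g_b(y)$, with $w(y)=\prod_j w_j(y_j)$,
is nonsingular and has no zero entry. Every matrix in $GL_2(\overline{\mathbb Q})$ is a product of copies of $K$ and diagonal matrices.
\end{lemma}

\begin{proof}
Take $w(y)=t^{\omega(y)}$, where $\omega$ is an integer linear function with distinct values on all words. Each entry of $K$ is a nonzero Laurent polynomial in $t$. Also
\[
\det K=\sum_{\{y,y'\}}t^{\omega(y)+\omega(y')}\big(g_0(y)g_1(y')-g_0(y')g_1(y)\big)^2 .
\]
Among the pairs with a nonzero bracket, the greedy choice is the unique one of largest exponent. So a large integer $t$ works.

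Put $D=\mathrm{diag}(s,-1/s)$ with $s^2=K(1,1)/K(0,0)$. Then $DKD=(\det K)K^{-1}$, so the invertible products form a group. It contains the diagonal torus $T$ and $KTK^{-1}$. These two tori generate a closed connected subgroup that contains $T$ and has no invariant line. The only such subgroup is $GL_2$.
\end{proof}

\begin{theorem}\label{hard}
If $\F$ has an obstruction, then $\PH(\F\cup\{\Lambda\})$ is \#P-hard.
\end{theorem}

\begin{proof}
Join $g$ to $g^r$ along $V$. The remaining intervals are $U,U^r,Y^r,Y$, in this cyclic order. Join $d$ such gadgets into a ring along their $U$ intervals. The ring carries one bit $a$, and has $d$ ports $(Y^r,Y)$ on its outside. A weight on a leg where $u_0,u_1$ differ multiplies it by any chosen function of $a$.

Now join ports of two rings with bits $a,b$. Give one copy of $Y$ the weights of Lemma \ref{gram}, and pin the other to a word $y$ with $g_0(y)g_1(y)\ne0$. The connection contributes $K(a,b)g_a(y)g_b(y)$, and weights in the rings cancel the last two factors. By Lemma \ref{gram}, a fixed path of rings realizes the interaction $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$.

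Replace the vertices of a planar graph by rings, and its edges by these paths. The network counts independent sets, and uses a fixed finite set of weights. Apply Lemma \ref{interp} and Theorem \ref{vadhan}.
\end{proof}

\textbf{From here until Theorem \ref{main}, we assume that $\F$ has no obstruction.}

\subsection{Triangle}

Consider an available signature with support $\{x,y,z\}$. A leg has \emph{type} $x$ if $y$ and $z$ agree on it and $x$ differs from them. Types $y$ and $z$ are defined likewise. It has type $*$ if it takes three colours. The triangle is \emph{nested} if at most one of the types $x,y,z$ occurs. It is a \emph{fork} if it has exactly three nonconstant legs, of types $x$, $y$ and $z$. Up to weights, names of colours and constant legs, a fork is the ternary Exactly One function.

\begin{lemma}\label{triangle}
An available triangle with at least three nonconstant legs is nested or a fork.
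\end{lemma}

\begin{proof}
Suppose it is neither. After renaming, there are a leg of type $x$ and a leg of type $y$ with only constant legs and $*$ legs between them. Join two unmirrored copies of the triangle along one of these $*$ legs. We get a triangle whose cyclic sequence of types is the old one with that leg deleted, written twice. It is again neither nested nor a fork. Repeating this, we may assume that only constant legs lie between the two legs.

Let $A$ be the leg of type $x$. Let $B$ consist of these constant legs and the leg of type $y$, and let $C$ be the remaining interval. The words $c_x,c_y,c_z$ on $C$ are not all equal.

If $c_y=c_z$, the triangle is an obstruction with $(U,V,Y)=(C,A,B)$. The case $c_x=c_z$ is symmetric.

If the three words are distinct, join the triangle to its mirror along $C$. The result has three support points, and is an obstruction with $(U,V,Y)=(A^r,A,BB^r)$.

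If $c_x=c_y$, all nonconstant legs of $C$ have type $z$. There are at least two, since we do not have a fork. Start instead from the leg of type $y$ and the next leg of type $z$. The remaining interval contains legs of types $x$ and $z$, so its three words are distinct, and the previous case applies.
\end{proof}

\section{Elementary transformations}\label{ele}

\subsection{Cable}

A \emph{cable} is a pair $S=(s_0,s_1)$ of words that differ in exactly one position. Put $S^r=(s_0^r,s_1^r)$. A Boolean function $h$ is \emph{available on} the cables $(S^1,\dots,S^k)$ if
\[
\sum_z h(z)\,\delta_{s^1_{z_1}\cdots s^k_{z_k}}
\]
is available. Cables behave as directed Boolean edges. A leg on $S$ can be joined to a leg on $S^r$, and it can be weighted.

\begin{lemma}\label{cable}
Consider a closed plane network of available signatures, restricted to lists of at most two colours, with a valid colouring $x$. On an edge with two colours, name $x_e$ by $0$ and the other colour by $1$. The halves of these edges can be given cables such that the following hold.
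\begin{enumerate}
\item The varying position of a cable carries the two colours of its edge, and opposite halves have cables $S$ and $S^r$.
\item Each $f_v$, as a Boolean function of its two-colour legs, is available on their cables.
\item Each $\delta_{s_0}$ is available. Hence a leg that is constantly $0$ can be removed.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be the set of words $u$ for which $\delta_u$ is available. It contains $cc$ for each colour $c$. It is closed under rotation, reversal, inserting one word into another, and deleting a factor $cc$. Therefore $N$ is exactly the set of words that are trivial in the group $\Gamma=\langle [n]\mid N\rangle$.

The word that $x$ shows around a vertex lies in $N$, by pinning. A closed curve that avoids the vertices can be contracted, so the colours it crosses form a trivial word. Hence we can give each region $P$ of the embedding a word $h_P$, such that $h_P\,x_e\,h_Q^r\in N$ whenever $e$ has the regions $P,Q$ on its two sides.

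Suppose a half-edge has $P$ before it and $Q$ after it, going anticlockwise around its vertex. Encode its colour $c$ by the word $h_P\,c\,h_Q^r$. The opposite half gets the reversed word. The encoded $f_v$ is obtained by inserting $h_Q^rh_Q\in N$ at each corner, so it is available. The code of $x_e$ lies in $N$. This gives the third claim, and lets us remove the legs with one colour.
\end{proof}

Write $S\approx T$ if the binary equality is available on $(S^r,T)$. A leg on $S$ can then be converted into a leg on $T$. Bare edges, mirrors and composition show that $\approx$ is an equivalence relation. Rotation shows that $S\approx T$ implies $S^r\approx T^r$. In the setting of Lemma \ref{cable}, let $S_i$ be the cable of leg $i$ of $f_v$. If $f_v$ has a move from $\emptyset$ to $\{i,j\}$, then removing the other legs and adjusting a weight gives $S_i^r\approx S_j$.

\subsection{Merge, slash and exchange}

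The \emph{merge} is the Boolean function that is $1$ if $z_1=z_2+z_3$ as integers, and $0$ otherwise. The \emph{sign crossover} $C$ is $(-1)^{z_1z_2}$ if $z_1=z_3$ and $z_2=z_4$, and $0$ otherwise.

\begin{lemma}\label{merge}
In the setting of Lemma \ref{cable}, suppose some $f_v$ has a face with support $\{\emptyset,\{i,j\},\{j,l\}\}$, and put $S=S_j$. Then the merge is available on $(S,S^r,S^r)$ and on $(S^r,S,S)$, and $C$ is available on $(S^r,S^r,S,S)$.
\end{lemma}

\begin{proof}
Remove the constant legs of the face, and convert legs $i$ and $l$ to $S^r$. After weighting, this is the first merge. The second is its mirror.

Take two parallel cables with the same direction. Split one of them by a merge, give the branch weight $t$, and merge the branch into the other cable. This is the slash of \cite{Xia}. It fixes $00$ and $11$, and acts on the span of $10$ and $01$ by an elementary triangular matrix. Both directions of the slash are possible.

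Thus each slash and each weighting fixes $00$, acts on the span of $10,01$ by some matrix $B$, and multiplies $11$ by $\det B$. Their products give every invertible $B$. The choice $B=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ gives $C$.
\end{proof}

By rotating this gadget, we can exchange any two adjacent legs on $S$ or $S^r$, at the cost of a sign when both are $1$. Lemmas \ref{cable} and \ref{merge} do not use the absence of obstructions.

\subsection{Pairs of colours}

A pair $\{a,b\}$ of distinct colours is called
\begin{itemize}
\item \emph{copying}, if it is the pair on a leg of an available move of length at least $3$;
\item \emph{matching}, if it is the pair on a leg of an available fork;
\item \emph{free}, if the slices of $a,b$ overlap on a leg of some available signature;
\item \emph{mixing}, if the slices of $a,b$ are skew on a leg of some available signature.
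\end{itemize}
For a free pair, pinning and weighting give $\delta_a+\delta_b$, accompanied by constant legs. For a mixing pair, join the signature to its mirror along all other legs. By Lemma \ref{gram}, every invertible matrix on $\{a,b\}$ is then available.

Two transfer rules follow by attaching one signature to another. If a move of length $2$ has a matching pair on one leg, the pair on its other leg is matching. If an available nonsingular $2\times2$ matrix, possibly with constant legs, has a mixing pair on one leg, the pair on its other leg is mixing.

\begin{lemma}\label{pairs}
A copying pair is neither mixing nor matching. A matching pair is not free, and hence not mixing.
\end{lemma}

\begin{proof}
Take a move of length at least $3$. Attaching a nonsingular matrix without zeros to a changed leg gives an obstruction, with $Y$ that leg. Attaching a fork gives a triangle that contradicts Lemma \ref{triangle}.

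Let $\{a,b\}$ be the pair on the leg of type $x$ of a fork. Join the fork to its mirror along all legs, and use the colouring $x$ in Lemmas \ref{cable} and \ref{merge}. We get $C$ on cables whose varying position carries $a,b$. If the pair is free, attach $\delta_a+\delta_b$ to the fourth cable. One bit now passes from the third cable to the first, and the slices on the second cable are $(1,1)$ and $(1,-1)$. This is an obstruction.
\end{proof}

\subsection{Getting matchgates}

\begin{lemma}\label{matchgate}
In the setting of Lemma \ref{cable}, suppose all moves of all $f_v$ have length $2$. Link two half-edges if they form an edge, or if some move changes both. Suppose the two-colour half-edges are connected by these links, and some leg is linked by moves to two different legs. Then every $f_v$ is a matchgate signature.
\end{lemma}

\begin{proof}
We first show that the moves at any one support point $p$ of $f_v$ connect the same sets of legs as all moves do. Suppose no move at $p$ meets both sides of a partition $J_1,J_2$ of the legs. Let $p'$ be reached from $p$ by a move, say inside $J_1$. Suppose a move from $p'$ to $p''$ changes a leg of $J_1$ and a leg $j\in J_2$. Pin all legs on which $p,p''$ agree. In this face some move at $p$ changes $j$, and its other leg must lie in $J_1$, a contradiction. So the property passes from $p$ to $p'$, and hence to all support points.

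In particular, some $f_v$ has moves from $\emptyset$ to $\{i,j\}$ and to $\{j,l\}$. These three points form a face, since the even subsets of $\{i,j,l\}$ form a simplex. Lemma \ref{merge} applies with $S=S_j$, and the pair of $S$ is matching. Following the links, every cable is equivalent to $S$ or $S^r$.

Fix a vertex. Convert its legs to $S$ or $S^r$, and scale its signature $f$ so that $f(\emptyset)=1$. If $g,h$ are available on this sequence of cables, so is their exterior product $g\wedge h$. Indeed, place them side by side, exchange legs until corresponding legs are adjacent, and merge those. The exchanges give exactly the signs of the exterior product.

The element $f$ is even. Let $Q=\sum_{i<j}A_{ij}\xi_i\xi_j$ be its quadratic part. Pinning and weighting $f$ give each $1-A_{ij}\xi_i\xi_j$. Hence
\[
f\wedge\prod_{i<j}(1-A_{ij}\xi_i\xi_j)=f\wedge\exp(-Q)
\]
is available. It is even, with constant term $1$ and no quadratic part. If it is not $1$, it has a move at $\emptyset$ of length at least $4$. Then the pair of $S$ is copying, contrary to Lemma \ref{pairs}. So $f=\exp(Q)$, and Theorem \ref{fkt} applies.
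\end{proof}

\section{Canonical form}\label{can}

In this section $f\ne0$ is available, with support $R$. We consider only the colours that occur in $R$. A linear function is \emph{generic} if it has distinct values on all tuples.

\subsection{Wall}

Fix a leg $i$. For generic $\omega$, let $x^a(\omega)$ maximize $\omega$ among the points of $R$ with colour $a$ on $i$. Any set of these points is the support of a face, as we see by changing $\omega$ on leg $i$ only. Every move that changes $i$ from $a$ to $b$ has the form $\{x^a(\omega),x^b(\omega)\}$, as we see by perturbing the function that defines it. Let $\Delta_{ab}(\omega)$ be the set of legs on which these two points differ.

We can pass between any two generic functions by crossing one hyperplane $\omega(x)=\omega(y)$ at a time. At a general point of such a \emph{wall}, tied tuples differ by $\pm d$ for one fixed vector $d$. So during a crossing, each $x^a$ either stays or is shifted by $d$.

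\begin{lemma}\label{wall}
\begin{enumerate}
\item If $\Delta_{ab}$ changes at a wall, exactly one of $x^a,x^b$ is shifted, and the three points involved form a triangle that is not nested. If $|\Delta_{ab}(\omega)|\ge3$ for some $\omega$, then $\Delta_{ab}$ is constant.
\item For distinct $a,b,c$, two of the sets $\Delta_{ab}(\omega),\Delta_{bc}(\omega),\Delta_{ac}(\omega)$ are equal and contain the third.
\end{enumerate}
\end{lemma}

\begin{proof}
If both points or neither are shifted, their difference does not change. If only $x^a$ is shifted, we get a triangle in which leg $i$ has type $x^b$. If this triangle is nested, both sides at $x^b$ change all its nonconstant legs, so $\Delta_{ab}$ does not change. If it is not nested, all its sides have length at most $2$, by Lemma \ref{triangle}. This proves the first claim.

In the triangle $\{x^a,x^b,x^c\}$, leg $i$ has type $*$. The triangle is nested, by Lemma \ref{triangle} if it has three or more nonconstant legs, and trivially otherwise. This is the second claim.
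\end{proof}

It follows that for each $\omega$, a maximal one among the sets $\Delta_{ab}(\omega)$ contains all the others. Call it $\Delta^i(\omega)$. It also follows that ``$a=b$ or $\Delta_{ab}(\omega)\ne\Delta^i(\omega)$'' is an equivalence relation. If leg $i$ is not constant, it has at least two classes.

\subsection{Wire}

A mixing pair can be connected to only one other leg.

\begin{lemma}\label{wire}
Suppose $\{a,b\}$ is mixing, and its two slices on leg $i$ of $f$ are linearly independent. Then there are a leg $m$ and colour sets $A\supseteq\{a,b\}$ and $B$ with the following properties. On $R$, we have $x_i\in A$ if and only if $x_m\in B$. Whenever $x_i\in A$,
\[
f(x)=K(x_i,x_m)\,g(y),
\]
where $y$ is the tuple on the other legs, and $K$ is a matrix whose rows $a,b$ are independent.
\end{lemma}

\begin{proof}
In the first three steps we restrict leg $i$ to $\{a,b\}$. We may then change its basis freely.

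\emph{Step 1.} For a generic $\omega$, let $p$ be the best point in the union of the supports of the two slices $f_a,f_b$. Change the basis so that $f_a(p)\ne0=f_b(p)$, and let $q$ be the best point of $f_b$. Then $(a,p),(b,q)$ form a move. The pair is not copying, so $p,q$ differ on exactly one leg $m$. Let $K_y$ be the matrix $f(\cdot,\cdot,y)$ on legs $i,m$. We have found $y_0$ such that $K=K_{y_0}$ has rank $2$.

\emph{Step 2.} We claim that if columns $c,d$ of some $K_y$ are independent, then on these columns every $K_{y'}$ is a multiple of $K_y$.

Restrict $m$ to $\{c,d\}$, which is a mixing pair by the transfer rule. The tuples $y'$ with $K_{y'}\ne0$ span a polytope, and its edges connect them. So it suffices to treat a neighbour $y'$ of $y$. Pass to the face of $f$ that uses only $y$ and $y'$. Change the bases on $i,m$ so that $K_y$ is the identity, and name the colours of both legs $0,1$. If $K_{y'}$ is not scalar, conjugate it to an upper triangular matrix with nonzero entry $(0,1)$. Then the points
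\[
(0,0,y),\qquad(1,1,y),\qquad(0,1,y')
\]
form a face. Indeed, they maximize $x_m-x_i-\varepsilon$, where $\varepsilon$ is $0$ at $y$ and $1$ at $y'$. This triangle has legs of three different types, so it is a fork. Then $\{a,b\}$ is matching, contrary to Lemma \ref{pairs}.

\emph{Step 3.} Let $c,d$ be independent columns of $K$, and define $g$ by $K_y=g(y)K$ on them. A nonzero column of $K$ is independent of column $c$ or column $d$. By Step 2, it obeys the same equation.

Suppose column $e$ is zero in $K$ but nonzero in some $K_y$. Every such $y$ has $g(y)=0$. Otherwise Step 2, applied at $y$ to $e$ and one of $c,d$, would make column $e$ of $K$ nonzero. Column $e$ of $K_y$ is independent of, say, column $c$ of $K$. Change the basis so that the latter is $\delta_a$, and restrict $m$ to $\{c,e\}$. Choose a generic $\omega$ that strongly favours colour $c$ on $m$. The best point of $f_a$ has colour $c$ on $m$, and $g\ne0$ there. The best point of $f_b$ has colour $e$ on $m$, and $g=0$ there. They form a move of length at least $3$, a contradiction. So $f=Kg$ on rows $a,b$.

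\emph{Step 4.} Now let $K$ be the full matrix $f(\cdot,\cdot,y_0)$. Call a pair of rows, or of columns, good if it is mixing and independent in $K$. Steps 2 and 3 apply to every good pair. A column that is nonzero on a good pair of rows lies in a nonsingular $2\times2$ submatrix on those rows. So it belongs to a good pair of columns, and the shared entries show that the two pairs have the same $g$. The same holds with rows and columns interchanged.

Let $A,B$ be the rows and columns reachable from $a,b$ through nonzero entries of $K$. Then $f=Kg$ on all these rows and on all these columns, which proves the lemma.
\end{proof}

There are two possibilities in this lemma. If $A$ contains all colours of leg $i$, then $K$ is a tensor factor of $f$. Otherwise $m\in\Delta^i(\omega)$ and $i\in\Delta^m(\omega)$ for every $\omega$.

\subsection{Block}

Link two legs if some move changes both, or if some pinning of all other legs leaves a matrix of rank at least $2$ on them. The connected sets of legs are the \emph{blocks} of $f$. Restricting to lists can only refine the blocks.

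Let $R_J$ be the projection of $R$ to a set $J$ of legs. Call two of its tuples adjacent if they agree on some leg. The connected components of $R_J$ are its \emph{parts}.

\begin{theorem}\label{form}
The support $R$ is the Cartesian product of the $R_J$ over all blocks $J$. Each block is of one of four kinds.
\begin{description}
\item[Unary.] $J$ is one leg, and carries a tensor factor of $f$.
\item[Binary.] $J$ has two legs. Adjacent tuples of $R_J$ have proportional slices. Pinning the other legs at a support point leaves a matrix of rank at least $2$.
\item[Split.] $|J|\ge3$, and $R_J$ has at least two parts. Two colours $a,b$ on a leg of $J$ have $\Delta_{ab}(\omega)=J$ exactly when they belong to different parts.
\item[Matchgate.] $|J|\ge3$, and each leg of $J$ has two twin classes. If we keep one colour from each class, the moves in $J$ have length $2$ and connect its legs. Colours from different classes form matching pairs.
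\end{description}
\end{theorem}

\begin{proof}
Suppose no move meets both a set $J$ and its complement. Given $p,p'\in R$, start at $p$ and follow moves that increase the agreement with $p'$ outside $J$. They do not change $J$, so we reach the tuple that equals $p$ on $J$ and $p'$ elsewhere. Thus $R$ is a product over the sets of legs connected by moves, and hence over the blocks.

Suppose legs $i,j$ are not connected by moves, but some pinning gives a matrix of rank at least $2$ on them. Its support is a rectangle, so it has two skew rows. Lemma \ref{wire} applies, and necessarily $m=j$. No move changes both legs, so they carry a tensor factor of $f$ and form a whole block. Every other block is therefore connected by moves alone.

\emph{One or two legs.} In a block with one leg, all slices have the same support. They are proportional, since otherwise Lemma \ref{wire} would link the leg to another one. In a block with two legs, take tuples $(a,c),(b,c)$. The slices of $a,b$ overlap. Either they are proportional, or Lemma \ref{wire} applies with $m$ the other leg of the block. In both cases the two tuples have proportional slices. For the rank, either the block is a tensor factor as above, or a move changes both legs and $R_J$ is not a rectangle.

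\emph{A block with a move of length at least $3$.} Let this move change $i$. Then $I=\Delta^i(\omega)$ has size at least $3$ for some $\omega$. By Lemma \ref{wall}, $\Delta^i(\omega')\supseteq I$ for every $\omega'$, and by symmetry they are equal. The equivalence classes of the colours of $i$ are constant too. Every move that changes $i$ stays inside $I$, and one of them changes all of $I$.

The same argument applies to any $j\in I$, and gives a set $I'\supseteq I$. A move that changes all of $I'$ changes $i$, so $I'=I$. Hence $I$ is the block.

Let $a,b$ be inequivalent colours of $i$. They cannot both occur with one colour $c$ on a leg $j\in I$, because an $\omega$ strongly favouring $c$ on $j$ would give $j\notin\Delta_{ab}(\omega)$. For equivalent $a,b$, the points $x^a,x^b$ agree on some leg of $I$. So the classes correspond to the parts, and the block is split.

\emph{A block $J$ with $|J|\ge3$ whose moves have length at most $2$.} A move of length $2$ does not exchange twins. Otherwise swapping these twins would give two other support points with the same midpoint. All choices of one colour from each twin class give isomorphic supports. So after making such a choice, the moves still connect $J$, and no twins remain on $J$.

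A move of length $1$ on $i\in J$ would now give skew slices, and Lemma \ref{wire} would give a leg $m$. In either possibility of that lemma, no move of length at most $2$ links $\{i,m\}$ to a third leg. This contradicts $|J|\ge3$. Hence all moves in $J$ have length $2$.

For $i\in J$ and fixed $\omega$, all the sets $\Delta_{ab}(\omega)$ therefore equal one set $\{i,j\}$. Leg $j$ then has at least as many colours as $i$. By symmetry and connectivity, all legs of $J$ have the same number of colours.

Some leg $i$ is linked by moves to two different legs. So at some wall, $\Delta^i$ changes from $\{i,j\}$ to $\{i,l\}$. By Lemma \ref{wall}, for every two colours $a,b$ of $i$, exactly one of $x^a,x^b$ is shifted. This is impossible with three colours, so there are two. The triangle at this wall has three nonconstant legs and is not nested. It is a fork, so the pair on $i$ is matching. The transfer rule extends this to all legs of $J$.
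\end{proof}

\section{Domain collapse}\label{col}

\subsection{Joining blocks}

Take a block $J$ of a list restriction of a signature in $\F$, and pin the other legs at a support point. We call the result a \emph{piece}, and from now on its legs are those of $J$.

A \emph{consistent tree} consists of pieces joined along single legs in the shape of a tree, such that joined legs use the same set of colours. It is a planar gadget, with the pinned legs left dangling. Every tuple of a piece extends to a valid colouring of the tree. The \emph{colour graph} of the tree has a node for each edge and each colour on it, where dangling edges are included and pinned legs are not. Two nodes are adjacent if they occur together in a tuple of a piece. Each component of this graph meets every edge.

\begin{lemma}\label{split}
If a consistent tree has a split piece and no unary piece, its colour graph is disconnected.
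\end{lemma}

\begin{proof}
Grow the tree from the split piece. Let $G$ be the signature of the current subtree under generic weights. We show by induction that its support on the unpinned legs has at least two parts. There are at least three such legs, and a move between two parts changes all of them. So these legs form a split block of $G$.

Attach a piece $H$ at leg $e$. Let $\pi$ partition the colours of $e$ by the parts of $G$. Pairs separated by $\pi$ are copying. If $H$ were a matchgate piece, some pair would be separated both by $\pi$ and by the twin classes of $H$, contrary to Lemma \ref{pairs}.

Let $\tau$ partition the colours of $e$ by the parts of $H$ if $H$ is split, and by its twin classes if $H$ is binary. Both partitions have at least two classes. In the binary case, two colours separated by both $\pi$ and $\tau$ have disjoint rows in $H$, since they are not mixing.

We claim that any class of $\pi$ and any class of $\tau$ are disjoint or comparable. Otherwise there are colours $a,b,c$ such that $\pi$ separates $c$ from $a,b$, and $\tau$ separates $a$ from $b,c$, with $a,b$ in one class of $\pi$ and $b,c$ in one class of $\tau$. Take the triangles $\{x^a,x^b,x^c\}$ at $e$, in $G$ and in $H$. Besides $e$, the first has at least two nonconstant legs, one of them of type $x^c$. The second has a leg of type $x^a$. Neither has a leg of type $x^b$. Joining them along $e$ contradicts Lemma \ref{triangle}.

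So a largest class $P$ of the two partitions is a proper subset that is a union of classes of each. The colour on any unpinned leg of the new subtree determines whether $x_e\in P$. This completes the induction.

Finally, two valid colourings that agree on an inner edge can be recombined there, so their boundary values lie in the same part. Thus different parts lie in different components of the colour graph.
\end{proof}

\begin{lemma}\label{path}
Consider a consistent path that starts at a leg of a matchgate piece and continues through binary pieces. The colours of each edge fall into two classes, which are the twin classes at the start and are preserved by every binary piece. The path cannot end in a unary piece. If it ends in a matchgate piece, the two classes are the twin classes there.
\end{lemma}

\begin{proof}
We maintain that colours from different classes form matching pairs. Such pairs are not free, so their rows in the next binary piece are disjoint. This defines the classes on the next edge, and the transfer rule shows that its pairs from different classes are matching. Twins form free pairs, so twins in the last piece lie in one class. This gives the last two claims.
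\end{proof}

\begin{lemma}\label{chain}
Suppose a consistent path of binary pieces has a connected colour graph. Then each of its blocks carries a tensor factor of the restricted signature from which it comes.
\end{lemma}

\begin{proof}
Let $a,b$ be colours of an edge. A walk from $a$ to $b$ in the colour graph follows a closed walk along the path. Join copies of the pieces along this closed walk, with generic weights. The resulting matrix has a nonzero entry $(a,b)$. Its entry $(a,a)$ is also nonzero, because $a$ extends to a colouring of the path. So every pair on every edge is free.

Let $J=\{i,j\}$ be one of the blocks, of a signature $f$. It suffices to show that the two ends $(a,c),(b,d)$ of any move of $R_J$ have proportional slices. For length $1$ this is Theorem \ref{form}. For length $2$, take the face $f'$ of $f$ that uses only these two tuples. Their slices have the same support.

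Suppose they are not proportional. Attaching $\delta_a+\delta_b$ to leg $i$ shows that $\{c,d\}$ is mixing. Apply Lemma \ref{wire} to leg $j$ of $f'$. We must have $m=i$, since $c$ and $d$ force different colours on $i$. So the slices are proportional, a contradiction.
\end{proof}

\subsection{Independence of components}

Give each edge of a plane network over $\F$ a list of colours of nonzero weight, and restrict the signatures to these lists. The \emph{block graph} has the blocks of the restricted signatures as nodes, and the edges of the network as edges. Its components may cross inside a vertex, and a signature need not be the tensor product of its blocks. The next lemma shows that the total weight factors anyway.

\begin{lemma}\label{product}
Let $E_1$ be the edge set of a union of components of the block graph, and let $E_2$ consist of the other edges. The valid colourings form a product $X_1\times X_2$, and on this product
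\[
W(x_1,x_2)\,W(y_1,y_2)=W(x_1,y_2)\,W(y_1,x_2).
\]
\end{lemma}

\begin{proof}
The first claim follows from Theorem \ref{form}. Call $x_1\neq y_1$ close if no third element of $X_1$ takes the colour of $x_1$ or $y_1$ on every edge. By induction on Hamming distance, close pairs connect $X_1$, and likewise $X_2$. So we may assume that both pairs are close. Restrict the lists to their colours. Let $\alpha\subseteq E_1$ and $\beta\subseteq E_2$ be the sets of edges that have two colours.

Suppose an edge of $\alpha$ has a mixing pair. At each of its ends, either the leg is a unary tensor factor, or Lemma \ref{wire} gives a nonsingular binary tensor factor. In the second case, the factor leads to an edge of $\alpha$ that also has a mixing pair. Following these factors gives a path or cycle whose variables occur in a separate factor of $W$. By closeness, it is all of $\alpha$. The equation follows.

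Now suppose no edge of $\alpha$ has a mixing pair. Choose a simple arc that avoids the vertices, first crosses an edge $e\in\alpha$, then crosses only constant edges, and last crosses an edge of $\beta$. It can be obtained from any arc between $\alpha$ and $\beta$ by taking a minimal subarc and extending it slightly. Slit the sphere along this arc. We get a gadget in which the two ends $e',e''$ of $e$ are adjacent legs.

Let $G$ be its signature under generic weights. Its support is the product of a relation on $e',e''$, which contains $00$ and $11$, and a relation on the other legs. If the first relation is $\{00,11\}$, the slices $G(0,0,\cdot)$ and $G(1,1,\cdot)$ are proportional, since $G$ is not an obstruction. Otherwise the slices on $e'$ overlap, and so do those on $e''$. The pair is not mixing, so both legs are tensor factors, and the same conclusion holds.

By closeness, the four values of $W$ are entries of these two slices, up to products of edge weights. Those products cancel in the equation.
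\end{proof}

\subsection{Dichotomy}

\begin{theorem}\label{main}
Let $\F$ be a finite set of complex algebraic signatures on any finite domain, closed under mirrors. If $\F$ has an obstruction, then $\PWH(\F)$ is \#P-hard, even with positive integer weights. Otherwise $\PWH(\F)$ can be solved in deterministic polynomial time.
\end{theorem}

\begin{proof}
Hardness is Theorem \ref{hard}, with distinct primes on the diagonal of $\Lambda$. Suppose there is no obstruction.

We work with lists, starting from the colours of nonzero weight. Repeatedly delete from an edge any colour that is missing from the restricted support at one of its ends. This preserves the valid colourings. If a list becomes empty, the value is $0$. The blocks of all list restrictions can be read from a fixed finite table.

Consider a component of the block graph that has a nonconstant edge. Omit its unary blocks, and cut edges until a consistent tree remains. By Lemmas \ref{split}, \ref{path} and \ref{chain}, one of the following cases applies. We can find it in polynomial time.
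\begin{enumerate}
\item[(a)] The colour graph of the tree is disconnected. Divide its components into two nonempty groups. This divides each list into two nonempty sublists, where for a cut edge we use one of its halves. A valid colouring uses only first sublists or only second sublists.
\item[(b)] The component is a path or cycle of unary and binary tensor factors. This includes a single edge between two unary blocks.
\item[(c)] The component consists of matchgate blocks, joined by paths as in Lemma \ref{path}.
\end{enumerate}
In case (c), choose one \emph{representative} colouring of each path $P$ in each class $s\in\{0,1\}$. The classes are twin classes at both ends. So replacing the colouring of $P$ by another one of the same class preserves validity. Keeping only the representative colours gives a Boolean network, all of whose moves have length $2$.

\emph{Finding a valid colouring.} The components can be treated separately. In case (a), recurse on both choices of sublists. In case (b), use dynamic programming. In case (c), apply Theorem \ref{kkr} to the Boolean network. That theorem also applies when the class of one path is prescribed.

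\emph{Computing the value.} Find a valid colouring $x$, or return $0$. For each component $D$, let $Z_D$ be the value when all edges outside $D$ are pinned to $x$. By Lemma \ref{product},
\[
Z=W(x)\prod_D\frac{Z_D}{W(x)} .
\]
In case (a), $Z_D$ is the sum of two recursively computed values. In case (b), it is computed by multiplying matrices.

In case (c), for each path $P$ and class $s$, look for a valid colouring $y$ of the Boolean network that has class $s$ on $P$. If there is none, put $\rho_{P,s}=0$. Otherwise, recursively compute the value with $P$ restricted to class $s$ and all other edges pinned to $y$. Divide it by $W(y)$ to get $\rho_{P,s}$.

When $P$ is restricted to one class, its end legs become unary blocks. So $P$ becomes a union of components. By Lemma \ref{product}, replacing the representative on $P$ by another colouring of its class multiplies $W$ by a factor that does not depend on the other edges. Applying this to one path after another gives
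\[
Z_D=\sum_z W(z)\prod_P\rho_{P,z_P},
\]
where $z$ ranges over the valid colourings of the Boolean network, and $z_P$ is the class of $P$. Absorb each $\rho_{P,s}$ into the weight of an edge of $P$. The Boolean network has a valid colouring and satisfies Lemma \ref{matchgate}. So its signatures are matchgate signatures, from a fixed finite set. Theorem \ref{fkt} evaluates the sum.

In both procedures, a recursive call has strictly smaller lists on all edges that it still treats. So the depth is at most $n$. Each call does polynomial work and makes polynomially many calls. Every returned value is the value of the original network under some lists, and has polynomial size over a fixed number field. The total time is polynomial.
\end{proof}

One suitable signature can take the place of the weights.

\begin{corollary}\label{unweighted}
Suppose $\F$ is closed under mirrors, and contains a symmetric binary signature whose $n$ eigenvalues satisfy the lattice condition. Then the unweighted problem $\PH(\F)$ is \#P-hard or in polynomial time.
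\end{corollary}

\begin{proof}
The eigenvalues are distinct, so a complex orthogonal matrix with algebraic entries diagonalizes this signature. Applying that matrix to every leg of every signature preserves all values and the closure under mirrors. So we may assume $\Lambda\in\F$. Apply Theorems \ref{hard} and \ref{main}.
\end{proof}

\subsection{Symmetric signatures}

\begin{theorem}\label{symmetric}
There is an algorithm that assigns each finite set $\F$ of symmetric complex algebraic signatures, on any finite domain, to one of three classes.
\begin{enumerate}
\item $\WH(\F)$ is in polynomial time on all graphs.
\item $\WH(\F)$ is \#P-hard, and $\PWH(\F)$ is in polynomial time by an algorithm that uses planarity only in its calls to FKT.
\item $\PWH(\F)$ is \#P-hard.
\end{enumerate}
In the first two classes, each $f\in\F$ of arity $k\ge3$ has the form
\begin{equation}\label{normal}
f=\sum_s M_s^{\otimes k}h_s .
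\end{equation}
Here either $M_s$ is an $n\times1$ matrix and $h_s$ is a scalar, or $M_s$ is an $n\times2$ matrix and $h_s$ is a symmetric matchgate signature. All columns of all $M_s$ have pairwise disjoint supports.
\end{theorem}

\begin{proof}
We derive three decidable conditions from the absence of obstructions.

(i) \emph{Every nonzero list restriction is a tensor product over its blocks, and these are as in Theorem \ref{form}, apart from the claim about matching pairs.} By symmetry, we can make a block $J$ an interval. The two ends of a move of $R_J$ have slices with the same support. If the length is at least $2$, the slices are proportional, or we have an obstruction. If the length is $1$, either the two colours are twins, or Lemma \ref{wire} applies with $m\in J$. Again the slices are proportional.

(ii) \emph{Equation (\ref{normal}) holds.} The partition of the legs of $f\neq0$ into blocks is invariant under all permutations. So either all blocks are unary, which gives a term with one column, or there is one block. If this is a matchgate block, then $f=M^{\otimes k}h$, where the two columns of $M$ record the ratios between twins. Lemma \ref{matchgate}, applied to $h$ joined with its mirror, shows that $h$ is a matchgate signature. If the block is split, each part is symmetric, because a transposition fixes a third leg. So the parts use disjoint sets of colours, and we apply induction to each of them.

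(iii) \emph{The conclusions of Lemmas \ref{split} and \ref{path} hold for all consistent trees and paths.}

Conditions (i) and (ii) are finite tests. For (iii), summarize a tree with a chosen dangling edge by the colours of that edge, their partition into components of the colour graph, and whether a split piece occurs. The summary is determined by the piece at that edge and the summaries of its subtrees. There are finitely many summaries, so iteration finds all that occur. For paths, it is enough to track the two classes on the last edge.

If a condition fails, there is an obstruction, and we answer class 3. Suppose all three hold. Then the algorithm of Theorem \ref{main} is correct. Condition (i) replaces Lemmas \ref{chain} and \ref{product}, on any graph. Condition (ii) replaces Lemma \ref{matchgate}. Indeed, if all moves of a Boolean restriction have length $2$, then only one term of (\ref{normal}) survives, and no leg keeps two colours from one column. The restriction is then obtained from $h_s$ by flipping, weighting and fixing bits. For signatures of arity at most $2$ the conclusion is immediate.

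If no list restriction has a matchgate block, case (c) never occurs and planarity is never used. We answer class 1.

Otherwise a fork is available, by the first two paragraphs of the proof of Lemma \ref{matchgate}. Lemmas \ref{cable} and \ref{merge} then give $C$ on cables. Add to $\F$ the ordinary crossover of two edges, which is free in general graphs. Composing $C$ with an ordinary crossing of cables gives two parallel cables with the factor $(-1)^{z_1z_2}$. This is an obstruction, with $U,V$ the two ends of one cable. By Theorem \ref{hard}, $\WH(\F)$ is \#P-hard, and we answer class 2.
\end{proof}

For asymmetric signatures, planarity helps in a second way, through Lemma \ref{product}. Take the Boolean equality of arity $4$ together with $C$. The edges that are forced to be equal form Eulerian subgraphs. Two of these cross an even number of times, so their mutual signs cancel, and the planar problem is easy. Parity arguments of this kind appear for the six-vertex model in \cite{CFS}. On general graphs the weighted problem is \#P-hard, by the last paragraph of the proof above. The algorithm of Theorem \ref{main} shows that this factorization and FKT are the only uses of planarity needed on any domain.

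Two questions remain. We have not shown that the existence of an obstruction is decidable for asymmetric signatures, and \cite{Whi} suggests that it may not be. Also, without edge weights or the signature of Corollary \ref{unweighted}, faces need not be available. Further tractable problems then appear, such as Gauss sums and products of Ising models, and their classification is not given here.

\begin{thebibliography}{99}

\bibitem{BGW} A.~V. Borovik, I.~M. Gelfand, and N.~White. \emph{Coxeter Matroids}. Birkh\"auser, 2003.

\bibitem{CFcol} J.-Y. Cai and Z.~Fu. A collapse theorem for holographic algorithms with matchgates on domain size at most 4. \emph{Inf. Comput.}, 239:149--169, 2014.

\bibitem{CFuni} J.-Y. Cai and Z.~Fu. Holographic algorithm with matchgates is universal for planar \#CSP over Boolean domain. arXiv:1603.07046.

\bibitem{CFGW} J.-Y. Cai, Z.~Fu, H.~Guo, and T.~Williams. A Holant dichotomy: Is the FKT algorithm universal? arXiv:1505.02993.

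\bibitem{CFS} J.-Y. Cai, Z.~Fu, and S.~Shao. New planar P-time computable six-vertex models and a complete complexity classification. In \emph{SODA}, 2021.

\bibitem{CG} J.-Y. Cai and A.~Gorenstein. Matchgates revisited. \emph{Theory of Computing}, 10:167--197, 2014.

\bibitem{CGW} J.-Y. Cai, H.~Guo, and T.~Williams. The complexity of counting edge colorings and a dichotomy for some higher domain Holant problems. arXiv:1404.4020.

\bibitem{CL} J.-Y. Cai and P.~Lu. Holographic algorithms: The power of dimensionality resolved. \emph{Theor. Comput. Sci.}, 410(18):1618--1628, 2009.

\bibitem{CLX} J.-Y. Cai, P.~Lu, and M.~Xia. Holographic algorithms with matchgates capture precisely tractable planar \#CSP. In \emph{FOCS}, pages 427--436, 2010.

\bibitem{CT} J.-Y. Cai and Z.~Tang. Entrywise logarithmic matrix algebra and dichotomy of planar graph homomorphisms. arXiv:2610.00828.

\bibitem{Chen} S.~Chen. Basis collapse for holographic algorithms over all domain sizes. In \emph{STOC}, 2016. arXiv:1511.00778.

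\bibitem{FCST} A.~Fan, J.-Y. Cai, S.~Shao, and Z.~Tang. New planar algorithms and a full complexity classification of the eight-vertex model. arXiv:2602.11292.

\bibitem{GW} H.~Guo and T.~Williams. The complexity of planar Boolean \#CSP with complex weights. arXiv:1212.2284.

\bibitem{Kas} P.~W. Kasteleyn. Graph theory and crystal physics. In \emph{Graph Theory and Theoretical Physics}, pages 43--110. Academic Press, 1967.

\bibitem{KKR} A.~Kazda, V.~Kolmogorov, and M.~Rol\'inek. Even delta-matroids and the complexity of planar Boolean CSPs. In \emph{SODA}, 2017. arXiv:1602.03124.

\bibitem{LX} A.~Li and M.~Xia. A theory for Valiant's matchcircuits. In \emph{STACS}, pages 491--502, 2008.

\bibitem{Li} Z.~Li. A Holant$^*$ dichotomy for real symmetric signatures on every fixed finite domain. arXiv:2612.22598.

\bibitem{LMhom} C.~Liu and B.~Meng. A dichotomy for planar graph homomorphisms with nonnegative weights. arXiv:2610.05412.

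\bibitem{LMfail} C.~Liu and B.~Meng. When matchgate base collapse fails. arXiv:2610.00079.

\bibitem{TF} H.~N.~V. Temperley and M.~E. Fisher. Dimer problem in statistical mechanics: an exact result. \emph{Philosophical Magazine}, 6:1061--1063, 1961.

\bibitem{Vad} S.~P. Vadhan. The complexity of counting in sparse, regular, and planar graphs. \emph{SIAM J. Comput.}, 31(2):398--427, 2001.

\bibitem{Val} L.~G. Valiant. Holographic algorithms. \emph{SIAM J. Comput.}, 37(5):1565--1594, 2008.

\bibitem{Whi} W.~Whistler. Tractability of planar counting problems is undecidable on small domains. arXiv:2612.20631.

\bibitem{Xia} M.~Xia. Base collapse of holographic algorithms. In \emph{STOC}, 2016. arXiv:1511.01230.

\bibitem{Zhou} Y.~Zhou. A dichotomy for complex-valued Holant problems on every finite domain. arXiv:2612.25884.

\end{thebibliography}

\end{document}
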